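\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=420pt,textheight=630pt,centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dA}{\mathrm{dA}}
\newcommand{\Ordo}{\mathrm{O}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\sz}{\mathrm{s}_\alpha}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
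\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\hat}{\widehat}

\begin{document}

\title[Planar orthogonal polynomials to exponential accuracy]
{Planar orthogonal polynomials and Bergman kernels to exponential accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Planar orthogonal polynomials, Bergman kernel, analytic symbol,
Wiener--Hopf equation}
\subjclass{Primary 42C05, 41A60, secondary 47B35, 60B20}

\begin{abstract}
We study orthogonal polynomials of degree proportional to $m$ for the planar
weight $\e^{-2mQ}$, where $Q$ is real-analytic near the edge of the droplet.
For connected droplets, Hedenmalm and Wennman obtained an expansion with error
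$\Ordo(\e^{-c\sqrt m})$, valid to a depth of order $m^{-1/4}$ inside the
droplet. We prove an expansion with error $\Ordo(\e^{-cm})$, valid to a fixed
depth, whose $j$-th coefficient is bounded by $C^{j+1}j!$. The error and the
coefficient bound are both of optimal order. The droplet may have several
components, in which case the leading term is a Szeg\H{o} kernel that oscillates
with $m$. We reach the same precision for off-spectral Berezin densities and for
the polynomial Bergman kernel across the edge. This yields an expansion of the
one-point function in the whole plane.
\end{abstract}
\maketitle

\section{Overview}
Let $P$ be the orthonormal polynomial of degree $n\approx\tau m$ for the measure
$\e^{-2mQ}\dA$. The main theorem of Hedenmalm and Wennman \cite{HW}, like that
of Hedenmalm \cite{H}, approximates $P$ with an error $\Ordo(\e^{-c\sqrt m})$
when the droplet is connected. The square root comes from an iteration which
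loses two derivatives for each power of $1/m$. We avoid that iteration. The
orthogonality relations amount to a Wiener--Hopf equation on the edge of the
droplet, and the underlying operator is inverted, up to an exponentially small
error, by the local Bergman kernel of the \emph{bulk}. What is left is the
identity plus a smoothing operator, and inverting this costs no derivatives. The
argument works for any number of boundary curves.

The results on orthogonal polynomials are stated in \S\ref{s:OP}, and those on
kernels in \S\ref{s:kernel}. The equation on the edge is derived in
\S\ref{s:derive} and solved in \S\ref{s:solve}. In \S\ref{s:proof} we return to
polynomials by $\bar\partial$-estimates and prove the theorems. Elementary
estimates for asymptotic series are deferred to \S\ref{s:series}.

The main result is Theorem~\ref{thm:main}. Corollary~\ref{cor:connected} is its
form in the setting of \cite{HW}, and Proposition~\ref{prop:sharp} shows that it
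is sharp. The global expansion of the one-point function is
Corollary~\ref{cor:density}.

\section{Orthogonal polynomials for droplets with a regular edge}\label{s:OP}

\subsection{Notation}
We write $\dA$ for area measure divided by $\pi$, and
$\varDelta=\partial\bar\partial$. As in \cite{HW}, $\erf$ is the entire function
\[
\erf(x)=(2\pi)^{-1/2}\int_{-\infty}^x\e^{-t^2/2}\dd t .
\]
Fix $\tau>0$, $\Lambda\ge0$, and a real $Q\in C^2(\C)$ with
$\liminf_{z\to\infty}Q(z)/\log|z|>\tau$. Throughout, $m$ is a large real number
and $n$ is an integer with $|n-\tau m|\le\Lambda$. The norm and inner product of
$L^2(\e^{-2mQ}\dA)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The subspace
of polynomials of degree at most $n$ is $\Pol_n$, and $\kk(z,w)$ is its
reproducing kernel. The orthonormal polynomial of degree $n$ with positive
leading coefficient is $P$. For a real-analytic function $f$, we write
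$f(z,\bar w)$ for its polarization, so that $f(z,\bar z)=f(z)$.

Positive constants $c,C$ may change from line to line. Neither they nor the
implicit constants depend on $m$, $n$, or the parameter $\alpha$ introduced
below. An \emph{analytic symbol} on a set $U$ is a formal series
\[
f=\sum_{j\ge0}m^{-j}\hat f_j,\qquad \sup_U|\hat f_j|\le C^{j+1}j!,
\]
with coefficients holomorphic in $z$, or in $(z,\bar w)$ for functions of two
points. The coefficients may depend on $\alpha$, but not otherwise on $m$ or
$n$. We put $f^\approx=\sum_{j\le\varepsilon m}m^{-j}\hat f_j$ for a fixed
$\varepsilon\in(0,1/(2C)]$. The choice of $\varepsilon$ affects $f^\approx$ only
by $\Ordo(\e^{-cm})$.

\subsection{Potential theoretic background}
Let $\check Q$ be the largest subharmonic minorant of $Q$ which is at most
$\tau\log|z|+\Ordo(1)$ at infinity, and let $\calS=\{\check Q=Q\}$ be the
droplet. Then $\calS$ is compact, and $\check Q$ is $C^{1,1}$-smooth, harmonic
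off $\calS$, and equal to $\tau\log|z|+\Ordo(1)$ at infinity \cite{HM,ST}.

We call a component $\Omega$ of $\hat\C\setminus\calS$ \emph{regular} if
\begin{enumerate}
\item[(i)] $\Gamma=\partial\Omega$ consists of $\nu<\infty$ disjoint
real-analytic Jordan curves;
\item[(ii)] $Q$ is real-analytic with $\varDelta Q>0$ near $\Gamma$;
\item[(iii)] $\Omega\cup\calS$ is a neighborhood of $\Gamma$.
\end{enumerate}
The setting of \cite{HW} is that of the unbounded component with $\nu=1$.
Closures and neighborhoods of $\Omega$ are taken in the sphere $\hat\C$.

For regular $\Omega$, the function $\check Q|_\Omega$ extends across $\Gamma$ to
a harmonic function $\breve Q$. The difference $Q-\breve Q$ is positive in
$\Omega$ and vanishes to exactly second order on $\Gamma$. Hence
$Q-\breve Q=V^2$, where $V>0$ in $\Omega$, $V$ is real-analytic near $\Gamma$,
and $|\nabla V|^2=2\varDelta Q$ on $\Gamma$.

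Choose a point $z_k$ in each bounded component $D_k$ of
$\C\setminus\overline\Omega$, and put $\tau_k=2\int_{D_k}\varDelta\check Q\,\dA$.
If $\infty\in\Omega$, then $\sum\tau_k=\tau$. The harmonic function
$\breve Q-\sum\tau_k\log|z-z_k|$ has no periods. It therefore equals
$\Re\mathcal Q_0$ with $\mathcal Q_0$ holomorphic near $\overline\Omega$. Choose
integers $n_k$ such that the numbers $\alpha_k=n_k-m\tau_k$ satisfy
$|\alpha_k|\le\Lambda+\nu$. If $\infty\in\Omega$, we also require that
$\sum n_k=n$ and that $\mathcal Q_0(\infty)$ is real. Put
\[
E=\e^{m\mathcal Q_0}\prod_k(z-z_k)^{n_k},\qquad
\omega=\prod_k|z-z_k|^{2\alpha_k}.
\]
Then
\begin{equation}\label{eq:E}
|E|^2\e^{-2mQ}=\omega\,\e^{-2mV^2},
\end{equation}
and $q/E$ is holomorphic near $\overline\Omega$ for every $q\in\Pol_n$.

Let $H^2$ be the closure in $L^2(\Gamma)$ of the functions holomorphic near
$\overline\Omega$. We denote by $\sz(z,w)$ the reproducing kernel of $H^2$ for
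the inner product
\begin{equation}\label{eq:szego}
\frac1{2\sqrt\pi}\int_\Gamma F\,\overline G\,
\frac{\omega}{\sqrt{\varDelta Q}}\,|\dd z| .
\end{equation}

\subsection{The main result}
\begin{thm}\label{thm:main}
Suppose that the unbounded component $\Omega$ is regular. There are a fixed
neighborhood $\Omega'$ of $\overline\Omega$ and an analytic symbol $F$ on
$\Omega'$, with $\hat F_0=\sz(\cdot,\infty)/\sqrt{\sz(\infty,\infty)}$, such that
\[
P=m^{\frac14}E\,\big(F^\approx+\Ordo(\e^{-cm})\big)
\qquad\text{uniformly on }\Omega'.
\]
If $\chi$ is a fixed smooth cut-off function, supported in $\Omega'$ and equal to
$1$ near $\overline\Omega$, then also
\[
\big\|P-m^{\frac14}\chi EF^\approx\big\|=\Ordo(\e^{-cm}).
\]
\end{thm}

\begin{cor}\label{cor:zeros}
In the setting of Theorem~\ref{thm:main}, there is a fixed neighborhood of
$\overline\Omega$ in which $P$ has at most $\nu-1$ zeros for all large $m$.
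\end{cor}

If $\nu=1$ and $n=\tau m$, then $\alpha=0$ and $E=\phi^n\e^{m\mathcal Q}$. Here
$\phi$ maps $\Omega$ conformally onto the exterior disk with
$\phi(\infty)=\infty$ and $\phi'(\infty)>0$, while $\mathcal Q$ is bounded and
holomorphic in $\Omega$, real at infinity, and has $\Re\mathcal Q=Q$ on $\Gamma$.

\begin{cor}\label{cor:connected}
Suppose in addition that $\nu=1$ and $n=\tau m$. There is an analytic symbol
$h+\ii h^*$ on a fixed neighborhood of $\overline\Omega$, with real part $h$ and
with $h^*(\infty)=0$, such that on this neighborhood
\[
P=m^{\frac14}\phi^n\e^{m\mathcal Q+h^\approx+\ii(h^\approx)^*}
\big(1+\Ordo(\e^{-cm})\big).
\]
The $L^2$-estimate of Theorem~\ref{thm:main} holds with
$\e^{h^\approx+\ii(h^\approx)^*}$ in place of $F^\approx$.
\end{cor}

Asymptotic expansions are unique, so $h$ is the series of \cite{HW}. Neither its
growth nor the error term can be improved, apart from the values of $C$ and $c$.

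\begin{prop}\label{prop:sharp}
Let $\tau=1$, $n=m$ and $Q(z)=\frac12|z|^2$.
\begin{enumerate}
\item[(a)] The coefficients of $h$ are constants, and
$|\hat h_{2k-1}|\ge(2\pi)^{-2k}(2k-2)!$ for $k\ge1$.
\item[(b)] There is a smooth potential $\widetilde Q$ with the same $\check Q$
and $\calS$, equal to $Q$ near $\calS$, whose orthonormal polynomial is
$\widetilde P=\lambda_mP$ with $\lambda_m^2\ge1+\e^{-16m}$.
\end{enumerate}
\end{prop}

The two potentials in (b) have the same $E$ and the same symbol. Hence no method
of summing the series can give a superexponentially small error for both.

\subsection{Related work}
The expansion of $P$ was first obtained in \cite{HW1}, with errors
$\Ordo(m^{-N})$ and to a depth of order $(m^{-1}\log m)^{1/2}$. To our knowledge,
the best general results so far are those of \cite{H,HW}, with error
$\Ordo(\e^{-c\sqrt m})$ and depth of order $m^{-1/4}$. All three papers assume
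$\nu=1$. Kernel asymptotics away from the bulk, for simply connected $\Omega$,
are due to Hedenmalm and Wennman \cite{HW2} and to Ameur and Cronvall \cite{AC}.
For droplets with several components, Cronvall and Wennman \cite{CW} proved the
universality of the scaling limit at the edge by a method that avoids orthogonal
polynomials. Finer results are known for potentials with symmetries, see e.g.\
\cite{ACC,BY}. The oscillating leading term in Theorem~\ref{thm:main} is the
analogue of the one found by Widom \cite{W1} for orthogonality on a system of
curves.

Our proof borrows several ideas. The reduction to Toeplitz-type conditions on
$\Gamma$ and the $\bar\partial$-correction come from \cite{HW1,H}. The essential
outside input is the analytic local Bergman kernel of \cite{RSV,D,DHS}, and
Lemma~\ref{lem:inverse} is a version along $\Gamma$ of the formal factorization
of that kernel noted in \cite[\S3]{DHS}. We also use the classical identity
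expressing the defect of a product of Toeplitz operators by Hankel operators
\cite{W2}, and the Kerzman--Stein identity \cite{KS}. We do not treat singular
boundary points, or parts of $\partial\Omega$ where (iii) fails.

\section{The Bergman kernel and the Berezin density}\label{s:kernel}

\subsection{The local kernel}
The next result is due to Rouby, Sj\"ostrand and V\~u Ng\d{o}c \cite{RSV} and to
Deleporte \cite{D}. We quote it in the form of \cite[Theorem~1.1]{DHS}, made
pointwise by the submean inequality. The symbol is unique, so its local versions
agree on overlaps.

\begin{thm}\label{thm:local}
Let $Q$ be real-analytic with $\varDelta Q>0$ near a compact set $K$. There is an
analytic symbol $b(z,\bar w)$ on a neighborhood of $\{(z,z):z\in K\}$, with
$\hat b_0(z,\bar z)=2\varDelta Q(z)$, such that the kernel
\[
\LL(z,w)=m\,b^\approx(z,\bar w)\,\e^{2mQ(z,\bar w)}
\]
has the following property. Each point of $K$ has arbitrarily small
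neighborhoods $U'\Subset U$ such that, for $z\in U'$ and $f$ holomorphic in $U$,
\[
\Big|f(z)-\int_U\LL(z,w)f(w)\,\e^{-2mQ(w)}\dA(w)\Big|
\le C\e^{mQ(z)-cm}\|1_Uf\|.
\]
\end{thm}

\subsection{Off-spectral points and boundary points}
\begin{thm}\label{thm:kernel}
Let $\Omega$ be any regular component of $\hat\C\setminus\calS$, bounded or not.
\begin{enumerate}
\item[(a)] For each open set $U\Subset\Omega$ there are a neighborhood $\Omega'$
of $\overline\Omega$ and an analytic symbol $\Theta$ on $\Omega'\times U$, with
$\hat\Theta_0=\sz$, such that on $\Omega'\times U$
\begin{equation}\label{eq:off}
\kk(z,w)=m^{\frac12}E(z)\overline{E(w)}\,
\big(\Theta^\approx(z,w)+\Ordo(\e^{-cm})\big).
\end{equation}
\item[(b)] For each $d>0$ there is a neighborhood $\mathcal N$ of $\Gamma$ such
that a formula \eqref{eq:off}, with $\hat\Theta_0=\sz$, holds for
$z,w\in\mathcal N$ with $|z-w|>d$.
\item[(c)] There are $d>0$, a neighborhood $\mathcal N$ of $\Gamma$, and an
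analytic symbol $g$ such that for $z,w\in\mathcal N$ with $|z-w|<d$,
\[
\kk(z,w)=\LL(z,w)\erf\big(-2\sqrt m\,V(z,\bar w)\big)
+m^{\frac12}E(z)\overline{E(w)}\,\big(g^\approx(z,w)+\Ordo(\e^{-cm})\big).
\]
\end{enumerate}
\end{thm}

For $Q=\frac12|z|^2$, part (c) corresponds to Temme's uniform expansion of the
incomplete gamma function \cite{T}. Part (a) gives the off-spectral Berezin
density, a problem proposed in \cite{HW}: for $(z,w)\in\Omega'\times U$,
\[
\frac{|\kk(z,w)|^2}{\kk(w,w)}\,\e^{-2mQ(z)}
=m^{\frac12}\omega(z)\,\e^{-2mV(z)^2}
\Big(\frac{|\Theta^\approx(z,w)|^2}{\Theta^\approx(w,w)}+\Ordo(\e^{-cm})\Big).
\]

\subsection{The one-point function}
A global formula for the one-point function is the stated goal of the program
begun in \cite{HW}. We obtain the following one.

\begin{cor}\label{cor:density}
Suppose that $Q$ is real-analytic with $\varDelta Q>0$ near $\calS$, and that
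$\calS$ is the closure of an open set bounded by finitely many disjoint
real-analytic Jordan curves. Put $\mathrm K(z)=\kk(z,z)\e^{-2mQ(z)}$. For each
component $\Omega$ of $\hat\C\setminus\calS$, in a fixed neighborhood of
$\partial\Omega$ we have
\[
\mathrm K(z)=m\,b^\approx(z,\bar z)\erf\big(-2\sqrt m\,V(z)\big)
+m^{\frac12}\omega(z)\,g^\approx(z,z)\,\e^{-2mV(z)^2}+\Ordo(\e^{-cm}).
\]
On compact subsets of $\Omega$, which may contain $\infty$, we have
\[
\mathrm K(z)=m^{\frac12}\omega(z)\,\e^{-2mV(z)^2}
\big(\Theta^\approx(z,z)+\Ordo(\e^{-cm})\big).
\]
On compact subsets of the interior of $\calS$, we have
$\mathrm K(z)=m\,b^\approx(z,\bar z)+\Ordo(\e^{-cm})$.
\end{cor}

\section{Derivation of the equation on the edge}\label{s:derive}

In this section and the next, $\Omega$ is a regular component. We regard $m$ and
$\alpha$ as \emph{independent} parameters, with $\alpha$ in the compact cube
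$|\alpha_k|\le\Lambda+\nu$.

\subsection{Gevrey families}
A family $u=(u_m)_{m\ge m_0}$ in a Banach space $\mathscr B$ is called
\emph{Gevrey}, with coefficients $\hat u_j\in\mathscr B$, if
\[
|u|_N:=\sup_{m\ge m_0}m^N\Big\|u_m-\sum_{j<N}m^{-j}\hat u_j\Big\|_{\mathscr B}
\le C^{N+1}N!,\qquad N=0,1,2,\dots
\]
We allow $m_0$ to be increased, and usually omit the index $m$. The following
standard facts (cf.\ \cite{BK}) are proved in \S\ref{s:series}.

\begin{lem}\label{lem:gevrey}
{\rm(a)} The coefficients of a Gevrey family satisfy
$\|\hat u_j\|_{\mathscr B}\le C^{j+1}j!$. Conversely, given this bound and
$0<\varepsilon\le1/(2C)$, the sum $\sum_{j\le\varepsilon m}m^{-j}\hat u_j$ is
Gevrey with coefficients $\hat u_j$. A family is Gevrey with vanishing
coefficients if and only if it is $\Ordo(\e^{-cm})$.

{\rm(b)} Bounded bilinear maps take pairs of Gevrey families to Gevrey families,
and the formal series multiply.

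{\rm(c)} If $u$ is Gevrey in a unital Banach algebra and $\hat u_0=1$, then
$u^{-1}$, $u^{-1/2}$ and $\log u$ are Gevrey.

{\rm(d)} If $f$ is Gevrey in the space of bounded holomorphic $\mathscr B$-valued
functions on $|t|<2\delta$, then
$\sqrt m\int_{-\delta}^\delta f(t)\e^{-2mt^2}\dd t$ is Gevrey in $\mathscr B$. If
$f$ does not depend on $m$, the coefficients are
$\sqrt{\pi/2}\,f^{(2j)}(0)/(8^jj!)$.
\end{lem}

\subsection{Coordinates along the edge}
Let $\X$ be the disjoint union of $\nu$ copies of $\R/2\pi\mathbb Z$, and let
$\X_r=\{|\Im x|<r\}$ be the corresponding union of strips. Let
$\gamma:\X\to\Gamma$ be a regular real-analytic parametrization with $\Omega$ on
the left. It extends conformally to some strip, and we use it to regard functions
near $\Gamma$ as functions of $x$. We put $\Omega_r=\Omega\cup\gamma(\X_r)$ and
\[
(F,G)=\int_\X F\,\overline G\,\dd x .
\]

In polarizations we write $y$ for the variable that replaces $\bar x$. Let
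$\mu(x,y)$ and $\beta(x,y)$ be the polarizations of $\omega|\gamma'|^2/\pi$ and
$b^\approx/\omega$. Since $V=0$ on $\Gamma$, we have
\[
V(x,y)=\frac{x-y}{2\ii}\,v(x,y),\qquad
v(x,x)=|\gamma'|\sqrt{2\varDelta Q}>0\quad\text{for }x\in\X .
\]
The implicit function theorem gives holomorphic functions $X=X(y,t)$ and
$Y=Y(x,t)$ with
\[
V(X,y)=t,\quad X(y,0)=y,\qquad\qquad V(x,Y)=\ii t,\quad Y(x,0)=x.
\]
At $t=0$, their $t$-derivatives are $X_t=2\ii/v$ and $Y_t=2/v$.

Fix $\sigma>0$ so small that all these functions are holomorphic and bounded for
base points in $\X_{11\sigma}$ and small $|x-y|$ or $|t|$, and that
$\overline{\Omega_{11\sigma}}\ne\hat\C$ and
$\Omega_{11\sigma}\subset\Omega\cup\calS$. Then fix $\delta>0$ so small that, for
$|t|\le3\delta$, we stay in this region, $Y$ is injective in $t$, and $|X-y|$ and
$|Y-x|$ are less than $\sigma/2$. Both $\sigma$ and $\delta$ may be taken as
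small as we please. Define
\begin{align}
\bA F(y)&=\sqrt m\int_{-\delta}^\delta
F(X)\,\mu(X,y)\,\frac{X_t}{2\ii}\,\e^{-2mt^2}\dd t,\label{eq:A}\\
\bB F(x)&=\sqrt m\int_{-\delta}^\delta
F(Y)\,\beta(x,Y)\,Y_t\,\e^{-2mt^2}\dd t.\label{eq:B}
\end{align}

\subsection{Collapsing the area integral}
\begin{lem}\label{lem:collapse}
If $F$ and $G$ are holomorphic on $\X_\sigma$, then the integral over the collar
$\{|V|<\delta\}$ of $\Gamma$ is
\[
\sqrt m\int_{|V|<\delta}F\,\overline G\,\omega\,\e^{-2mV^2}\dA=(\bA F,G).
\]
\end{lem}

\begin{proof}
On the level curve $V=t$ we have $x=X(y,t)$ with $y=\bar x$. So Lebesgue measure
in the $x$-plane is
$\frac1{2\ii}\dd y\wedge\dd x=\frac{X_t}{2\ii}\dd y\wedge\dd t$, and the
left-hand side equals
\[
\sqrt m\int_{-\delta}^\delta\e^{-2mt^2}\int_{\{y:\,V(\bar y,y)=t\}}
F(X)\,\overline{G(\bar y)}\,\mu(X,y)\,\frac{X_t}{2\ii}\,\dd y\,\dd t .
\]
The inner integrand is holomorphic in $y\in\X_{\sigma/2}$. We move the contour to
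$\X$ and apply Fubini's theorem.
\end{proof}

Let $\bP$ be the orthogonal projection of $L^2(\X)$ onto $H^2$. By \eqref{eq:E}
and the lemma, we expect $\sqrt m\,EF$ to represent the functional
$q\mapsto(q/E,u)$ on $\Pol_n$ when $F$ solves the Wiener--Hopf equation
\begin{equation}\label{eq:master}
\bP\bA F=\bP u,\qquad F\in H^2 .
\end{equation}
This will be justified in Proposition~\ref{prop:represent}.

\section{Solving the equation on the edge}\label{s:solve}

\subsection{Commutators are smoothing}
For $r\in\R$, let $\Hs_r$ be the Hilbert space of Fourier series
$F=\sum_jF_j\e^{\ii jx}$, with $F_j\in\C^\nu$, normed by
\[
\|F\|_r^2=2\pi\sum_j|F_j|^2\e^{2r|j|}.
\]
Thus $\Hs_0=L^2(\X)$, and for $r>0$ the elements of $\Hs_r$ are holomorphic in
$\X_r$. Let $\bP_0$ be the projection onto the frequencies $j\ge0$. Let
$\mathscr M$ be the Banach space of operators $\bZ$ whose $\nu\times\nu$ matrix
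blocks in the Fourier basis satisfy
\[
\|\bZ\|_{\mathscr M}:=\sup_{l,j}|\bZ_{lj}|\,
\e^{10\sigma|l-j|-\sigma|j|}<\infty .
\]

\begin{lem}\label{lem:mapping}
{\rm(a)} $\bA$ and $\bB$ are Gevrey families in $\mathscr M$. Their coefficients
are differential operators with real-analytic coefficients, and $\hat\bA_0$ is
multiplication by $a=\omega|\gamma'|/(2\sqrt{\pi\varDelta Q})$.

{\rm(b)} $\bP-\bP_0$ is bounded from $\Hs_{-8\sigma}$ to $\Hs_{8\sigma}$. In
particular, $\bP$ is bounded on $\Hs_r$ for $|r|\le8\sigma$.

{\rm(c)} Each $\bZ\in\mathscr M$ maps $\Hs_r$ to $\Hs_{r-\sigma}$ for
$|r|\le8\sigma$, and the commutator $[\bP,\bZ]$ maps $\Hs_{-7\sigma}$ to
$\Hs_{7\sigma}$. The norms are at most $C\|\bZ\|_{\mathscr M}$.
\end{lem}

\begin{proof}
(a) We have
\[
\e^{-\ii jy}\bA[\e^{\ii j\cdot}](y)=\sqrt m\int_{-\delta}^\delta
\e^{\ii j(X-y)}\mu(X,y)\frac{X_t}{2\ii}\,\e^{-2mt^2}\dd t .
\]
After multiplication by $\e^{-\sigma|j|}$, the amplitudes form a bounded
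holomorphic function of $|t|<2\delta$ with values in
$\ell^\infty(\mathbb Z;H^\infty(\X_{10\sigma}))$. The $k$-th Fourier coefficient
of a function in $H^\infty(\X_{10\sigma})$ is $\Ordo(\e^{-10\sigma|k|})$. So the
claims for $\bA$ follow from Lemma~\ref{lem:gevrey}(d), with
$\hat\bA_0=\sqrt{\pi/2}\,\mu/v=a$. The same argument applies to $\bB$, as $\beta$
is Gevrey by Lemma~\ref{lem:gevrey}(a).

(b) Fix $z_*\in\C\setminus\overline{\Omega_{11\sigma}}$. The Cauchy integral
\begin{equation}\label{eq:cauchy}
\bC F(z)=\frac1{2\pi\ii}\int_\Gamma F(\xi)
\Big(\frac1{\xi-z}-\frac1{\xi-z_*}\Big)\dd\xi,\qquad z\in\Omega,
\end{equation}
defines a projection of $L^2(\X)$ onto $H^2$. The kernel of $\bP_0$ is
$(2\pi)^{-1}(1-\e^{\ii(x-y)})^{-1}$ on each component, for $\Im x>0$. The two
kernels have the same principal part on the diagonal. Hence $\bD=\bC-\bP_0$ has a
bounded holomorphic kernel on $\X_{10\sigma}\times\X_{10\sigma}$. It follows that
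$\bD$, $\bD^*$ and $\bK=\bC-\bC^*=\bD-\bD^*$ map $\Hs_{-8\sigma}$ to
$\Hs_{8\sigma}$. From $\bP\bC=\bC$, $\bC\bP=\bP$ and their adjoints, we get
$\bP=\bC-\bP\bK$ and $\bP=\bC^*+\bK\bP$. Therefore
\[
\bP-\bP_0=\bD-(\bP_0+\bD^*)\bK-\bK\bP\bK,
\]
and each term maps $\Hs_{-8\sigma}$ to $\Hs_{8\sigma}$.

(c) For $|r|\le8\sigma$ we have
$\e^{(r-\sigma)|l|}|\bZ_{lj}|\e^{-r|j|}\le\|\bZ\|_{\mathscr M}\e^{-\sigma|l-j|}$,
which gives the first claim by Schur's test. The $(l,j)$ block of $[\bP_0,\bZ]$
vanishes unless exactly one of $l,j$ is negative. In that case $|l-j|=|l|+|j|$,
so the block is at most $\|\bZ\|_{\mathscr M}\e^{-9\sigma(|l|+|j|)}$. Thus
$[\bP_0,\bZ]$ maps $\Hs_{-8\sigma}$ to $\Hs_{8\sigma}$. Finally,
$[\bP-\bP_0,\bZ]$ maps $\Hs_{-7\sigma}$ to $\Hs_{7\sigma}$ by (b) and the first
claim.
\end{proof}

\subsection{The local Bergman kernel inverts $\bA$}
Put $\ell(x,y)=m\beta(x,y)\e^{2mV(x,y)^2}$. If $E$ is a holomorphic function
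satisfying \eqref{eq:E} near a point of $\Gamma$, then polarization gives
\begin{equation}\label{eq:ell}
\LL(z,w)=E(z)\overline{E(w)}\,\ell(x,y),\qquad
z=\gamma(x),\quad w=\gamma(\bar y).
\end{equation}
Such an $E$ exists locally for every pair $(m,\alpha)$, since $\log\omega$ is
harmonic.

\begin{lem}\label{lem:inverse}
We have $\hat\bB_0=1/a$, and $\bA\bB=\bI+\Ordo(\e^{-cm})$ as operators from
$\Hs_{4\sigma}$ to $\Hs_0$.
\end{lem}

\begin{proof}
Fix $\alpha$, a point $x_0\in\X$, and a trigonometric polynomial $F$. We first
show that
\begin{equation}\label{eq:BA}
\bB\bA F(x_0)=F(x_0)+\Ordo(\e^{-cm}),
\end{equation}
where the constants may depend on these data. Theorem~\ref{thm:local}, applied to
$f=EF$, gives
\[
F(x_0)=\int_U F(x)\,\ell(x_0,\bar x)\,\omega\,\e^{-2mV^2}\dA+\Ordo(\e^{-cm})
\]
for a small neighborhood $U$ of $\gamma(x_0)$. With $x=x_0+\xi+\ii\eta$,
\[
\Re V(x_0,\bar x)^2-V(x,\bar x)^2
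=-\tfrac14v(x_0,x_0)^2(\xi^2+3\eta^2)+\Ordo(|x-x_0|^3).
\]
So we may replace $U$ by $\{|\xi|<\epsilon,\ |V|<\delta'\}$, where
$0<\delta'\ll\epsilon\ll\delta$ are fixed.

Now repeat the proof of Lemma~\ref{lem:collapse}, with $\ell(x_0,y)$ in place of
$\overline{G(\bar y)}$. Moving the $y$-contour to the real axis produces two
vertical segments of length $\Ordo(\delta')$ at $\Re y=x_0\pm\epsilon$. On these,
$\ell(x_0,y)$ is exponentially small. On the real segment we have
$|\ell(x_0,y)|\le Cm$, so extending the $t$-integration from $|t|<\delta'$ to
$|t|<\delta$ also has an exponentially small effect. Hence
\[
F(x_0)=m^{-\frac12}\int_{x_0-\epsilon}^{x_0+\epsilon}
\ell(x_0,y)\,\bA F(y)\,\dd y+\Ordo(\e^{-cm}).
\]
Substitute $y=Y(x_0,t)$, so that $\ell=m\beta\,\e^{-2mt^2}$. The new path is a
short arc through $t=0$, tangent to $\R$, and it lies in the sector
$|\Im t|\le\frac12|\Re t|$. As $\bA F$ is holomorphic on $\X_{10\sigma}$ and
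bounded uniformly in $m$, Cauchy's theorem lets us replace this arc by
$[-\delta,\delta]$ at an exponentially small cost. This proves \eqref{eq:BA}.

By \eqref{eq:BA}, the series $\sum m^{-j}\hat\bB_j$ is a left inverse of
$\sum m^{-j}\hat\bA_j$ in the ring of formal power series whose coefficients are
differential operators. The latter series is invertible in that ring, because
$\hat\bA_0=a>0$. So the left inverse is also a right inverse, and
$\hat\bB_0=1/a$. By Lemmas~\ref{lem:gevrey}(b) and \ref{lem:mapping}, $\bA\bB-\bI$
is a Gevrey family of operators $\Hs_{4\sigma}\to\Hs_0$, uniformly in $\alpha$.
Its coefficients vanish, and Lemma~\ref{lem:gevrey}(a) completes the proof.
\end{proof}

\subsection{The solution operator}
\begin{prop}\label{prop:WH}
There is a Gevrey family of operators $\bW:\Hs_{4\sigma}\to\Hs_{3\sigma}\cap H^2$
with the following properties.
\begin{enumerate}
\item[(a)] $\bP\bA\bW=\bP+\Ordo(\e^{-cm})$ as operators $\Hs_{4\sigma}\to\Hs_0$.
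\item[(b)] $\bW=\bB\bP_0+\bS$, where $\bS$ is a Gevrey family of operators
$\Hs_{-5\sigma}\to\Hs_{5\sigma}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\bH=\bP\bA[\bP,\bB]\bP$. By Lemma~\ref{lem:mapping}, this is a Gevrey family
of operators $\Hs_{-7\sigma}\to\Hs_{6\sigma}$, and in particular of operators on
$\Hs_0$. We have
\[
\bI+\hat\bH_0=(\bI-\bP)+(\bP a\bP)(\bP a^{-1}\bP).
\]
The two Toeplitz operators are positive definite on $H^2$, uniformly in $\alpha$.
So $\bI+\hat\bH_0$ has a uniformly bounded inverse on $\Hs_0$, and
$(\bI+\bH)^{-1}$ is Gevrey on $\Hs_0$ by Lemma~\ref{lem:gevrey}(c). Write
\[
(\bI+\bH)^{-1}=\bI+\bJ,\qquad \bJ=-\bH+\bH(\bI+\bH)^{-1}\bH .
\]
The second formula shows that $\bJ$ is Gevrey as a map
$\Hs_{-7\sigma}\to\Hs_{6\sigma}$. We define
\[
\bW=\bP\bB\bP(\bI+\bJ).
\]
Since $\bP\bB\bP=\bB\bP+[\bP,\bB]\bP$ and $\bP\bH=\bH$, Lemma~\ref{lem:inverse}
gives
\[
\bP\bA\bW=(\bP\bA\bB\bP+\bH)(\bI+\bJ)
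=\bP(\bI+\bH)(\bI+\bJ)+\Ordo(\e^{-cm})=\bP+\Ordo(\e^{-cm}).
\]
For (b), apply Lemma~\ref{lem:mapping} to each term of
\[
\bW-\bB\bP_0=[\bP,\bB]\bP+\bB(\bP-\bP_0)+\bP\bB\bP\bJ .\qedhere
\]
\end{proof}

By (a), the coefficients $\hat f_j\in H^2$ of $\bW u$ are determined by the
recursion
\begin{equation}\label{eq:recursion}
\bP(a\hat f_0)=\bP u,\qquad
\bP(a\hat f_j)=-\sum_{k=1}^j\bP\hat\bA_k\hat f_{j-k}\quad(j\ge1).
\end{equation}
Note that $(aF,G)$ is the inner product \eqref{eq:szego}. Note also that every
$F\in\Hs_{3\sigma}\cap H^2$ is holomorphic on $\Omega_{2\sigma}$, and bounded
there by $C\|F\|_{3\sigma}$ by the maximum principle.

\section{Deriving the asymptotic expansions}\label{s:proof}

From now on, $\alpha$ is again the parameter attached to $(m,n)$.

\subsection{Cut-off functions and $\bar\partial$-estimates}
Fix a smooth function $\chi$, supported in $\Omega_{2\sigma}$ and equal to $1$ on
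$\Omega_\sigma$. If $z$ lies in a fixed compact subset of $\C$ and $f$ is
holomorphic in the disk of radius $m^{-1/2}$ about $z$, then
\begin{equation}\label{eq:submean}
|f(z)|\,\e^{-mQ(z)}\le C\sqrt m\,\|f\|.
\end{equation}
This is the submean inequality, applied after replacing $Q$ by its first order
Taylor polynomial at $z$. Let $q\in\Pol_n$ and let $F$ be holomorphic on
$\Omega_{2\sigma}$. Using \eqref{eq:submean} on $\partial\Omega_r$, then
\eqref{eq:E} and the maximum principle, we get
\begin{equation}\label{eq:pointwise}
\sup_{\Omega_r}|q/E-F|\le C\sqrt m\,\e^{C_1mr^2}\|q-\chi EF\|,
\qquad 0<r\le\sigma/2,
\end{equation}
with $C$ and $C_1$ independent of $r$. Thus an exponentially small bound in norm
gives an exponentially small pointwise bound on some fixed $\Omega_r$.

The next lemma is a variant of the correction used in \cite{HW1}.

\begin{lem}\label{lem:dbar}
Let $K$ be a nonempty compact subset of the interior of $\calS$ on which
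$\varDelta Q>0$. If $f$ is smooth, $f=\Ordo(|z|^n)$ at infinity, and
$\bar\partial f$ is supported in $K$, then there is $p\in\Pol_n$ with
$\|p-f\|\le C\|\bar\partial f\|$.
\end{lem}

\begin{proof}
Let $U_0=\log|z|+\Ordo(1)$ be the logarithmic potential of a smooth probability
measure supported in a small disk in $\calS$ where $\varDelta Q>0$. Put
\[
\varphi=2m\check Q+2(n-\tau m)U_0+\log(1+|z|^2).
\]
For large $m$, this $C^{1,1}$ function is strictly subharmonic. On $K$ we have
$\varDelta\varphi\ge1$ and $\varphi\ge2mQ-C$. Since $Q-\check Q\ge c\log|z|$ near
infinity, $\varphi\le2mQ+C$ everywhere. H\"ormander's estimate \cite[\S4.2]{Ho}
gives a solution of $\bar\partial u=\bar\partial f$ with
\[
\int_\C|u|^2\e^{-\varphi}\dA
\le\int_\C|\bar\partial f|^2\frac{\e^{-\varphi}}{\varDelta\varphi}\,\dA .
\]
Hence $\|u\|\le C\|\bar\partial f\|$. Near infinity, $u$ is holomorphic and
$\varphi=(2n+2)\log|z|+\Ordo(1)$ for fixed $m$, so $u=\Ordo(|z|^{n-1})$. Take
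$p=f-u$.
\end{proof}

\begin{prop}\label{prop:represent}
For $u\in\Hs_{4\sigma}$, define $p_u\in\Pol_n$ by $\langle q,p_u\rangle=(q/E,u)$
for all $q\in\Pol_n$. Then
\[
\big\|p_u-\sqrt m\,\chi E\,\bW u\big\|\le C\e^{-cm}\|u\|_{4\sigma}.
\]
\end{prop}

\begin{proof}
Assume $\|u\|_{4\sigma}=1$, and put $f=\sqrt m\,\chi E\,\bW u$. The function
$\bW u$ is uniformly bounded on $\Omega_{2\sigma}$. On the part of
$\Omega_{2\sigma}$ outside the collar $\{|V|<\delta\}$ we have $V^2\ge c$, and
near infinity we have $V^2\ge c\log|z|$. By \eqref{eq:E}, both
$\|\bar\partial f\|$ and the norm of $f$ outside the collar are
$\Ordo(\e^{-cm})$. Lemma~\ref{lem:dbar} gives $p\in\Pol_n$ with
$\|p-f\|=\Ordo(\e^{-cm})$.

Let $q\in\Pol_n$ with $\|q\|=1$. Then $G=q/E$ lies in $H^2$, and
$\|G\|_0\le C\sqrt m$ by \eqref{eq:submean}. Lemma~\ref{lem:collapse} and
Proposition~\ref{prop:WH}(a) give
\[
\langle p,q\rangle=(\bA\bW u,G)+\Ordo(\e^{-cm})=(u,G)+\Ordo(\e^{-cm})
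=\langle p_u,q\rangle+\Ordo(\e^{-cm}).
\]
Taking the supremum over $q$, we obtain $\|p-p_u\|=\Ordo(\e^{-cm})$.
\end{proof}

\subsection{Off-spectral points and orthogonal polynomials}
For $w\in\Omega$, let $u_w$ be the complex conjugate on $\X$ of
\[
\frac{\gamma'}{2\pi\ii}\Big(\frac1{\gamma-w}-\frac1{\gamma-z_*}\Big).
\]
By \eqref{eq:cauchy}, $(G,u_w)=G(w)$ for $G\in H^2$. Hence, by
\eqref{eq:recursion}, the leading coefficient of $\bW u_w$ is $\sz(\cdot,w)$.

\begin{proof}[Proof of Theorem~\ref{thm:kernel}(a)]
Choose $\sigma$ so small that $u_w$ is a bounded holomorphic
$\Hs_{4\sigma}$-valued function of $\bar w$ for $w\in U$. We have
$p_{u_w}=\kk(\cdot,w)/\overline{E(w)}$. Proposition~\ref{prop:represent} and
\eqref{eq:pointwise} give \eqref{eq:off}, where $\Theta$ is the series of the
Gevrey family $\bW u_w(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\varkappa=(P/E)(\infty)>0$. For $q\in\Pol_n$ we have
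$(q/E)(\infty)=\varkappa\langle q,P\rangle$, so $p_{u_\infty}=\varkappa P$. With
$f=\bW u_\infty$, Proposition~\ref{prop:represent} says that
\begin{equation}\label{eq:kappaP}
\|\varkappa P-\sqrt m\,\chi Ef\|=\Ordo(\e^{-cm}).
\end{equation}
Evaluating at infinity by \eqref{eq:pointwise}, we find
$\varkappa^2=\sqrt m\,f(\infty)+\Ordo(\e^{-cm})$. The leading coefficient of
$f(\infty)$ is $\sz(\infty,\infty)$, which is bounded below uniformly in
$\alpha$. By Lemma~\ref{lem:gevrey}, $f/\sqrt{f(\infty)}$ is Gevrey in
$H^\infty(\Omega_{2\sigma})$. Its series $F$ is an analytic symbol with the
stated leading term, and $f/\sqrt{f(\infty)}=F^\approx+\Ordo(\e^{-cm})$.

Dividing \eqref{eq:kappaP} by $\varkappa$ gives the norm estimate, and
\eqref{eq:pointwise} gives the pointwise estimate on $\Omega'=\Omega_r$ for small
fixed $r$. By \eqref{eq:E}, replacing $\chi$ by another fixed cut-off function
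changes $m^{1/4}\chi EF^\approx$ by $\Ordo(\e^{-cm})$ in norm.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zeros}]
We first count the zeros of $f=\sz(\cdot,\infty)$ by a classical argument, cf.\
\cite{W1}. Define $\tilde f$ on $\Gamma$ by $\tilde f\,\dd z=\bar f a\,\dd x$.
Then $\int_\Gamma G\tilde f\,\dd z=G(\infty)$ for $G\in H^2$. Take
$G=1/(z-\xi)$ with $\xi\notin\overline\Omega$, and then $G=1$. By the jump
formula for Cauchy integrals, $\tilde f$ extends holomorphically to
$\overline\Omega$ with a simple zero at infinity.

The differential $f\tilde f\,\dd z$ is real along $\Gamma$. It therefore extends
by reflection to the Schottky double of $\Omega$, which has genus $\nu-1$. There
it has two simple poles, and hence $2\nu-2$ zeros. A zero of $f$ in $\Omega$
accounts for two of them by reflection. So does a zero of $f$ on $\Gamma$,
because $|\tilde f|\asymp|f|$ there. Thus $\hat F_0$ has at most $\nu-1$ zeros in
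$\overline\Omega$.

The function $\hat F_0$ depends continuously on $\alpha$ in $H^2$ and is
uniformly bounded on $\Omega'$. So it depends continuously on $\alpha$ locally
uniformly on $\Omega'$. As $\alpha$ ranges over a compact set, the claim follows
from Theorem~\ref{thm:main} and Rouch\'e's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:connected}]
By the preceding proof, $\hat F_0$ has a bounded holomorphic logarithm on some
simply connected $\Omega_r$. Lemma~\ref{lem:gevrey}(c) shows that
$\log F^\approx=\log\hat F_0+\log(F^\approx/\hat F_0)$ is Gevrey in
$H^\infty(\Omega_r)$. Let $h+\ii h^*$ be its series. Then
$F^\approx=\e^{h^\approx+\ii(h^\approx)^*}(1+\Ordo(\e^{-cm}))$. Since
$(P/E)(\infty)>0$, we may choose the branch so that $h^*(\infty)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Here $\calS$ is the closed unit disk, $E=z^m\e^{m/2}$, and
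$\|z^m\|^2=m!/m^{m+1}\le1$. Thus
$P/(m^{1/4}E)=(m^{m+1/2}\e^{-m}/m!)^{1/2}$. Stirling's series gives
$\hat h_{2k-1}=-B_{2k}/(4k(2k-1))$, and the Bernoulli numbers satisfy
$|B_{2k}|\ge2(2k)!(2\pi)^{-2k}$. This proves (a).

For (b), add to $Q$ a smooth radial function $\psi\ge0$, supported in
$2\le|z|\le5$ and equal to $1$ on $3\le|z|\le4$. By the maximum principle,
$\check Q$ and $\calS$ do not change. The orthogonal polynomial is still a
multiple of $z^m$, and $\|z^m\|^2$ decreases by at least
\[
(1-\e^{-2m})\int_{3<|z|<4}|z|^{2m}\e^{-m|z|^2}\dA\ge\e^{-16m}.\qedhere
\]
\end{proof}

\subsection{The kernel near the edge}
Evaluation at a point close to $\Gamma$ is not represented by an element of
$\Hs_{4\sigma}$. However, the exponential accuracy in
Proposition~\ref{prop:represent} allows us to use frequencies up to a small
multiple of $m$, and these suffice.

\begin{proof}[Proof of Theorem~\ref{thm:kernel}(b) and (c)]
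Write $z=\gamma(x)$ and $w=\gamma(\bar y)$ with $x,y\in\X_\rho$. The parameters
are chosen in the following order. First come $\sigma$ and $\delta$; in case (b)
we take $\delta$ small in terms of $d$. Then comes a small $\kappa>0$, and last
come $\rho$ and, in case (c), $d$. Put $M=\lceil\kappa m\rceil$ and
\[
u^M=\frac1{2\pi}\sum_{|j|<M}\e^{\ii j(\,\cdot\,-y)}
\]
on the component of $\X$ corresponding to $y$, with $u^M=0$ on the others.

\smallskip\noindent\emph{Step 1: truncation.}
Let $q\in\Pol_n$ with $\|q\|=1$, and put $G=q/E$. Then $(G,u^M)$ is a partial sum
of the Fourier series of $G$ at $\bar y$. By \eqref{eq:pointwise} with $F=0$, the
$j$-th Fourier coefficient of $G$ is at most $C\sqrt m\,\e^{C_1mr^2-r|j|}$. Taking
$r=\kappa/(4C_1)$ and $\rho\le r/4$, we get
\[
|q(w)/E(w)-(G,u^M)|\le C\sqrt m\,\e^{-\kappa rm/2}.
\]
This also bounds $\|\kk(\cdot,w)/\overline{E(w)}-p_{u^M}\|$. Next,
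$\|u^M\|_{4\sigma}\le C\e^{5\sigma\kappa m}$. So for small $\kappa$, the error in
Proposition~\ref{prop:represent} for $u=u^M$ is exponentially small, at a rate
independent of $\rho$. For small $\rho$, \eqref{eq:pointwise} now gives
\begin{equation}\label{eq:step1}
\frac{\kk(z,w)}{E(z)\overline{E(w)}}
=\sqrt m\,\big(\bB\bP_0u^M(x)+\bS u^M(x)\big)+\Ordo(\e^{-cm}).
\end{equation}
The full series $u^\infty$ is a bounded holomorphic $\Hs_{-5\sigma}$-valued
function of $y$, and $\|u^\infty-u^M\|_{-5\sigma}\le C\e^{-4\sigma M}$. By
Proposition~\ref{prop:WH}(b), $\bS u^M(x)$ is therefore a Gevrey family of bounded
holomorphic functions of $(x,y)$.

\smallskip\noindent\emph{Step 2: removing the truncation.}
If $x$ and $y$ lie in different components, then $\bB\bP_0u^M(x)=0$. Otherwise,
summing the geometric series in \eqref{eq:B} gives
\[
\bB\bP_0u^M(x)=\sqrt m\int_{-\delta}^\delta
\big(1-\e^{\ii M(Y-y)}\big)\Psi(t)\,\e^{-2mt^2}\dd t,\qquad
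\Psi(t)=\frac{\beta(x,Y)\,Y_t}{2\pi(1-\e^{\ii(Y-y)})}.
\]
The integrand as a whole is holomorphic for $|t|<2\delta$. Let $t=\xi+\ii\eta$
with $\eta\ge0$. Taylor's formula for $Y$ gives
$\Im(Y-y)\ge c_2\eta-C_2(|t|^2+\rho)$, with $c_2,C_2>0$ independent of $\kappa$
and $\rho$. If $\kappa\le1/C_2$, it follows that
\[
\log\big|\e^{\ii M(Y-y)-2mt^2}\big|
\le-m\,(\xi^2+c_2\kappa\eta-3\eta^2-\rho)+\Ordo(1).
\]
Put $\lambda=c_2\kappa/6$, where $\kappa$ is so small that $\lambda\le\delta/2$.
Let $\mathcal C$ be the path from $-\delta$ to $\delta$ along the upper three
sides of the rectangle $[-\delta,\delta]\times[0,\lambda]$. On $\mathcal C$, the
last bound is at most $-m(\lambda^2-\rho)+\Ordo(1)$. We take $\rho\le\lambda^2/2$.

In case (b), $\Psi$ is holomorphic and bounded for $|t|<2\delta$. In case (c),
its only pole there is $t_0=-\ii V(x,y)$, and we take $\rho$ and $d$ so small
that $|t_0|\le\lambda/2$. In both cases $\Psi$ is bounded on $\mathcal C$. Moving
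the path of integration to $\mathcal C$, we obtain
\begin{equation}\label{eq:step2}
\bB\bP_0u^M(x)=\sqrt m\int_{\mathcal C}\Psi(t)\,\e^{-2mt^2}\dd t+\Ordo(\e^{-cm}).
\end{equation}

\smallskip\noindent\emph{Step 3: evaluation.}
In case (b), we move $\mathcal C$ back to $[-\delta,\delta]$. By
Lemma~\ref{lem:gevrey}(d), \eqref{eq:step2} is Gevrey, and \eqref{eq:step1} gives
\eqref{eq:off}. For $w\in\Omega$, the leading coefficient is
$a^{-1}\bP_0u^\infty+\hat\bS_0u^\infty=\lim_M\hat\bW_0u^M$. This equals
$\sz(\cdot,w)$, since $(G,a\hat\bW_0u^M)=(G,u^M)\to G(w)$ for $G\in H^2$. The
identification extends to the other points by analytic continuation.

In case (c), we subtract the pole:
\[
\Psi(t)=\frac{\ii}{2\pi}\,\frac{\beta(x,y)}{t-t_0}+\widetilde\Psi(t).
\]
Here $\widetilde\Psi$ is a divided difference of $(t-t_0)\Psi(t)$, so it is a
Gevrey family of bounded holomorphic functions of $(t,x,y)$. By
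Lemma~\ref{lem:gevrey}(d), its contribution to \eqref{eq:step2} is Gevrey. In the
pole term, we replace $\mathcal C$ by the line $\Im t=\lambda$ at an
exponentially small cost. On this line,
$\ii/(t-t_0)=\int_0^\infty\e^{\ii s(t-t_0)}\dd s$. Hence, with
$V=V(x,y)=\ii t_0$,
\[
\frac{\ii}{2\pi}\int_{\Im t=\lambda}\frac{\e^{-2mt^2}}{t-t_0}\,\dd t
=\frac1{\sqrt{8\pi m}}\int_0^\infty\e^{-s^2/(8m)-sV}\dd s
=\e^{2mV^2}\erf(-2\sqrt m\,V).
\]
So the right-hand side of \eqref{eq:step1} equals $\ell(x,y)\erf(-2\sqrt m\,V)$
plus $\sqrt m$ times a Gevrey family. Let $g$ be the series of that family. In
view of \eqref{eq:ell}, this proves (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
All components of $\hat\C\setminus\calS$ are regular, so the first two formulas
follow from Theorem~\ref{thm:kernel} and \eqref{eq:E}. The third is the usual
localization argument. Take small sets $U'\Subset U$ in the interior of $\calS$
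as in Theorem~\ref{thm:local}, and a cut-off function $\theta$ supported in $U$
and equal to $1$ near $\overline{U'}$. For $z\in U'$, put
$f=\theta\,\overline{\LL(z,\cdot)}$. Since
$2\Re Q(z,\bar w)-Q(z)-Q(w)\le-c|z-w|^2$, we have
\[
\|\bar\partial f\|=\Ordo(\e^{mQ(z)-cm}),\qquad
q(z)=\langle q,f\rangle+\Ordo(\e^{mQ(z)-cm}\|q\|),\quad q\in\Pol_n .
\]
Lemma~\ref{lem:dbar} then gives $\|\kk(\cdot,z)-f\|=\Ordo(\e^{mQ(z)-cm})$. We
apply \eqref{eq:submean} at $z$, and use that $\kk(z,z)$ is real.
\end{proof}

\section{Estimates for asymptotic series}\label{s:series}

\begin{proof}[Proof of Lemma~\ref{lem:gevrey}]
Write $r_N(u)=u_m-\sum_{j<N}m^{-j}\hat u_j$.

(a) Since $\hat u_j=\lim_m m^jr_j(u)$, we have
$\|\hat u_j\|_{\mathscr B}\le|u|_j$. For the converse, put
$t_j=C^{j+1}j!\,m^{-j}$, so that $t_j/t_{j-1}=Cj/m$. If $N\le\varepsilon m$, the
remainder is at most $\sum_{N\le j\le\varepsilon m}t_j\le2t_N$. If
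$N>\varepsilon m$, it is at most
$\sum_{\varepsilon m<j<N}t_j\le N(C\varepsilon)^{-N}t_N$. For the last claim,
take $N=\lfloor m/(\e C)\rfloor$ in one direction, and use
$\e^{-cm}\le N!\,(cm)^{-N}$ in the other.

(b) We may write the bilinear map as a product of norm at most $1$. The identity
\[
r_N(uv)=\sum_{j<N}m^{-j}\hat u_j\,r_{N-j}(v)+r_N(u)\,v
\]
gives $|uv|_N\le\sum_{j=0}^N|u|_j|v|_{N-j}$. Now use $j!\,(N-j)!\le N!$.

(c) By the same inequalities, $\sum_N\rho^N|u|_N/N!$ is a submultiplicative norm.
The families for which it is finite form a Banach algebra, and they are Gevrey.
The norm of $u-1$ is at most $|u|_1/m_0+\sum_{N\ge1}C(C\rho)^N$, which is below
$\frac12$ for small $\rho$ and large $m_0$. So the power series of the three
functions about $1$ converge in this algebra.

(d) Suppose first that $f$ does not depend on $m$ and is bounded by $1$. Let $T$
be its Taylor polynomial of degree $2N-1$. Cauchy's estimates give
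$\|f-T\|_{\mathscr B}\le2(|t|/\delta)^{2N}$ for $|t|\le\delta$, and
$\|T\|_{\mathscr B}\le2(|t|/\delta)^{2N}$ for $|t|\ge\delta$. Hence the integral
differs from $\sqrt m\int_\R T\e^{-2mt^2}\dd t$ by at most
\[
2\delta^{-2N}\sqrt m\int_\R t^{2N}\e^{-2mt^2}\dd t\le C\delta^{-2N}N!\,m^{-N}.
\]
The Gaussian moments give the stated coefficients. So the integration map is
itself a Gevrey family of bounded operators, and the general case follows from
(b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACC} Y. Ameur, C. Charlier, J. Cronvall, \emph{The two-dimensional
Coulomb gas: fluctuations through a spectral gap}, arXiv:2210.13959.

\bibitem{AC} Y. Ameur, J. Cronvall, \emph{Szeg\H{o} type asymptotics for the
reproducing kernel in spaces of full-plane weighted polynomials}, Comm. Math.
Phys. \textbf{398} (2023); arXiv:2107.11148.

\bibitem{BK} L. Boutet de Monvel, P. Kr\'ee, \emph{Pseudo-differential operators
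and Gevrey classes}, Ann. Inst. Fourier \textbf{17} (1967), 295--323.

\bibitem{BY} S.-S. Byun, M. Yang, \emph{Determinantal Coulomb gas ensembles with
a class of discrete rotational symmetric potentials}, SIAM J. Math. Anal.
\textbf{55} (2023).

\bibitem{CW} J. Cronvall, A. Wennman, \emph{A direct approach to soft and hard
edge universality for random normal matrices}, arXiv:2511.18628.

\bibitem{D} A. Deleporte, \emph{Toeplitz operators with analytic symbols},
J. Geom. Anal. \textbf{31} (2021), 3915--3967.

\bibitem{DHS} A. Deleporte, M. Hitrik, J. Sj\"ostrand, \emph{A direct approach to
the analytic Bergman projection}, Ann. Fac. Sci. Toulouse Math. \textbf{33}
(2024); arXiv:2004.14606.

\bibitem{H} H. Hedenmalm, \emph{Soft Riemann--Hilbert problems and planar
orthogonal polynomials}, Comm. Pure Appl. Math. \textbf{77} (2024);
arXiv:2108.05270.

\bibitem{HM} H. Hedenmalm, N. Makarov, \emph{Coulomb gas ensembles and Laplacian
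growth}, Proc. London Math. Soc. \textbf{106} (2013), 859--907.

\bibitem{HW2} H. Hedenmalm, A. Wennman, \emph{Off-spectral analysis of Bergman
kernels}, Comm. Math. Phys. \textbf{373} (2020), 1049--1083.

\bibitem{HW1} H. Hedenmalm, A. Wennman, \emph{Planar orthogonal polynomials and
boundary universality in the random normal matrix model}, Acta Math.
\textbf{227} (2021), 309--406.

\bibitem{HW} H. Hedenmalm, A. Wennman, \emph{Berezin density and planar
orthogonal polynomials}, arXiv:2203.02254.

\bibitem{Ho} L. H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

\bibitem{KS} N. Kerzman, E. M. Stein, \emph{The Cauchy kernel, the Szeg\"o
kernel, and the Riemann mapping function}, Math. Ann. \textbf{236} (1978),
85--93.

\bibitem{RSV} O. Rouby, J. Sj\"ostrand, S. V\~u Ng\d{o}c, \emph{Analytic Bergman
operators in the semiclassical limit}, Duke Math. J. \textbf{169} (2020),
3033--3097.

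\bibitem{ST} E. B. Saff, V. Totik, \emph{Logarithmic potentials with external
fields}, Springer, 1997.

\bibitem{T} N. M. Temme, \emph{The asymptotic expansion of the incomplete gamma
functions}, SIAM J. Math. Anal. \textbf{10} (1979), 757--766.

\bibitem{W1} H. Widom, \emph{Extremal polynomials associated with a system of
curves in the complex plane}, Adv. Math. \textbf{3} (1969), 127--232.

\bibitem{W2} H. Widom, \emph{Asymptotic behavior of block Toeplitz matrices and
determinants. II}, Adv. Math. \textbf{21} (1976), 1--29.

\end{thebibliography}

\end{document}
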